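\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ch}[1]{{}^{\vee}#1}
\newcommand{\LG}{{}^{\vee}G^{\Gamma}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\wh}{\mathrm{wh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\st}{\mathsf{t}}

\title{Twisted Vogan duality for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
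\maketitle

\begin{abstract}
Let $A$ be a finite group of pinned automorphisms of a quasisplit real reductive group $G$. We lift the local Langlands Correspondence of Adams, Barbasch and Vogan to an $A$-equivariant equivalence of semisimple categories. We prove that the resulting pairing between twisted characters and twisted sheaves is diagonal in both the standard and the irreducible bases. There is no restriction on the group, the strong real form, the infinitesimal character or the order of the automorphism. As applications we obtain a Langlands classification and a Kazhdan--Lusztig formula for the inner forms of $G\rtimes A$, and an unconditional sheaf-theoretic twisted endoscopic lifting of L-packets and Arthur packets.
\end{abstract}

\section{Introduction}

Let $G$ be a connected complex reductive group with an inner class of real forms. In the theory of Adams, Barbasch and Vogan \cite{abv}, a complete geometric parameter $\xi$ indexes four objects. Two are representations of a strong real form, the standard representation $M(\xi)$ and its Langlands quotient $\pi(\xi)$. The other two are equivariant sheaves on the space $X(\LG)$ of geometric parameters, a constructible sheaf $\mu(\xi)$ and a perverse sheaf $P(\xi)$. \emph{Vogan duality} asserts that a single pairing of Grothendieck groups satisfies both
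\begin{equation}\label{vd}
\langle M(\xi),\mu(\zeta)\rangle=e(\xi)\,\delta_{\xi\zeta}
\quad\mbox{and}\quad
\langle \pi(\xi),P(\zeta)\rangle=e(\xi)(-1)^{d(\xi)}\,\delta_{\xi\zeta}
\end{equation}
(\cite{v4}, Theorem 1.24 \cite{abv}). Here $e(\xi)$ is the Kottwitz sign and $d(\xi)$ is the dimension of the orbit $S_\xi$ underlying $\xi$. Endoscopy for L-packets is expressed through the first identity, and endoscopy for Arthur packets through the second.

Twisted endoscopy calls for the same statement in the presence of an automorphism. Each fixed object must then carry an intertwining operator. These operators are unique only up to scalars, and there is no pairing until the scalars on the two sides have been matched. Christie and Mezo proved that the bijection $\pi(\xi)\leftrightarrow\xi$ is equivariant (Theorem 4.2 \cite{cm}). They defined twisted endoscopic lifting under the hypothesis that the operators can be normalized canonically. They left that hypothesis open, expressing doubt about it for general strong real forms, and they anticipated a twisted form of (\ref{vd}) (Sections 5.4 and 6 \cite{cm}).

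Progress since then has been of two kinds. The twisted form of (\ref{vd}) was proved for the outer involution of $\mathrm{GL}_N(\R)$ by Adams, Arancibia and Mezo \cite{aam}, and for $\mathrm{GL}_N(\C)$ by Arancibia and Mezo \cite{am}. These proofs rest on the Hecke modules of Lusztig and Vogan \cite{lv}, and on the extended parameters of Adams and Vogan \cite{av}, who compute the Hecke operators for an involution case by case. In another direction, Kaletha conjectured a refined Langlands correspondence for the inner forms of $G\rtimes A$, where $A$ is a finite group of pinned automorphisms, and proved it for tori \cite{kal}. Kaletha and Mezo have proved it for discrete parameters of real groups, character identities included \cite{km}. Over $p$-adic fields, a twisted form of (\ref{vd}) is a hypothesis in the recent work \cite{chl}.

We solve the normalization problem and prove the twisted form of (\ref{vd}) in general. Theorem \ref{equiv} lifts the equivariant bijection to an equivariant equivalence of categories, so that an intertwining operator for $\pi(\xi)$ determines one for $P(\xi)$. Theorem \ref{main}, our main result, states that both identities of (\ref{vd}) hold for the twisted objects so matched. It applies to every $G$, every strong real form, every infinitesimal character, and pinned automorphisms of every finite order.

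The proof uses no tables of twisted Hecke operators. In twisted rank one, a Hecke operator has two eigenspaces. We control one of them with Whittaker functionals and the other with the Euler form. We then show that the long intertwining functor determines the costandard objects, and finish with a comparison of weights. The use of the long intertwining functor was suggested by its relation to Serre duality, due to Gaitsgory and Yom Din \cite{gy}.

Sections \ref{recall} and \ref{auts} collect the untwisted theory and introduce the automorphisms. The equivalence is constructed in Section \ref{llc}, first on Cartan subgroups and then on $G$. Section \ref{duality} contains the proof of twisted duality. In Section \ref{endo} we deduce the parametrization predicted by Kaletha for all L-parameters, and the twisted lifting of Arthur packets.

One would further like to identify this lifting with the transfer of Kottwitz and Shelstad \cite{ks}, which would give Kaletha's character identities. We do not prove this, nor do we compare our parametrization with that of \cite{km} for discrete parameters. We work with the L-group rather than a general E-group, and we do not twist by a quasicharacter.

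\section{Recollections on the untwisted theory}\label{recall}

Fix a pinning $(B,T,\{X_\alpha\})$ of $G$, preserved by an antiholomorphic involution $\delta_0$. Our extended group is $G\rtimes\langle\delta_0\rangle$, with the Whittaker datum defined by the pinning, and $\LG=\ch G\rtimes\langle\ch\delta_0\rangle$ is the L-group. Fix a finite $\delta_0$-stable subgroup $J\subset Z(G)$. We consider strong real forms $\delta$ with $\delta^2\in J$; every strong real form occurs for some $J$. The corresponding cover $\ch G^Q$ of $\ch G$ is the dual group of $G/J$.

Let $\sigma_{\mathrm{cpt}}$ be the compact conjugation defined by the pinning. Put $x_0=\delta_0\sigma_{\mathrm{cpt}}$ and $\mathcal X=\{x\in Gx_0: x^2\in J\}$. Each strong real form is conjugate to one which commutes with $\sigma_{\mathrm{cpt}}$, and to such a $\delta$ we attach $x=\delta^{-1}\sigma_{\mathrm{cpt}}\in\mathcal X$. This identifies representations of strong real forms with the category $\mathcal M$ of $G$-equivariant families $(V_x)_{x\in\mathcal X}$ of finite-length $(\mathfrak g,G^x)$-modules. Let $\mathcal P$ be the category of finite-length $\ch G^Q$-equivariant perverse sheaves on $X(\LG)$. We write $\mathcal M_\lambda$, $\mathcal P_\lambda$ and $X_\lambda$ for the parts with infinitesimal character $\lambda$. A \emph{component} of $X_\lambda$ means the $\ch G$-saturation of a connected component.

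Write $R$, $R^+$, $W$, $\rho$ as usual, and $R(\lambda)$, $R^+(\lambda)$, $W(\lambda)$ for their integral versions. Put $\Lambda=X^*(T)$, $\Lambda_J=X^*(T/J)$ and $\e(u)=\exp(2\pi iu)$, so that $\ch T=\ft^*/\Lambda$ and $\ch T^Q=\ft^*/\Lambda_J$. The Tits representative of $w\in W$, in $G$ or in the dual group, is $\sigma_w$. In the dual group
\begin{equation}\label{tits}
\e(\rho/2)\,\sigma_w\,\e(-\rho/2)=\sigma_{w^{-1}}^{-1}.
\end{equation}
A \emph{type} is an involution $\theta$ of $T$ in the coset $Wx_0$. If $-\theta$ acts on $\Lambda$ as $z\,\ch\delta_0$ with $z\in W$, put $y_\theta=\e(\rho/2)\sigma_z\ch\delta_0$. Then $y_\theta^2=\e(\rho)$.

Suppose $\lambda\in\ft^*$ is regular and integrally dominant. Let $\mathcal B$ be the flag variety and $b_0\in \mathcal B$ the Borel subgroup opposite to $B$. Let $\mathcal D_\lambda$ be the twisted differential operators which act on $\mathcal O(\lambda-\rho)$ when this line bundle exists. Global sections $\Gamma$ identify $G$-equivariant $\mathcal D_\lambda$-modules on $\mathcal X\times\mathcal B$ with $\mathcal M_\lambda$.

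The $G$-orbits on $\mathcal X\times\mathcal B$ are represented by the points $(x,b_0)$, where $x$ runs over the $T$-orbits in the sets
\[
\mathcal X_\theta=\{x\in\mathcal X: x \mbox{ normalizes $T$ and acts on it by }\theta\}.
\]
Each $\mathcal X_\theta$ is a torsor under $Z_\theta=\{t\in T:t\theta(t)\in J\}$. Up to a constant depending only on the conjugacy class of $x$, an orbit of type $\theta$ has dimension
\begin{equation}\label{dim}
\tfrac12\left(\#\{\alpha\in R^+:\theta\alpha<0\}+\dim\ft^{-\theta}\right).
\end{equation}
Equivariant connections on the orbits of type $\theta$ form the category $\mathcal C_\theta$ of $T$-equivariant vector bundles on $\mathcal X_\theta$ on whose fibres $\ft^\theta$ acts by $\lambda-\rho$. A simple $\mathcal V_\xi\in\mathcal C_\theta$ has extensions $\Delta_\xi=j_!\mathcal V_\xi$, $\IC_\xi=j_{!*}\mathcal V_\xi$ and $\nabla_\xi=j_*\mathcal V_\xi$, with $\Gamma\Delta_\xi=M(\xi)$ and $\Gamma\IC_\xi=\pi(\xi)$. For $n\in\Lambda$ put $\mathcal L(n)=\mathcal X_\theta\times\C_n$.

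On the dual side, let $\ch G(\lambda)$ be the connected centralizer of $\e(\lambda)$, with Borel subgroup $\ch B(\lambda)$ given by $R^+(\lambda)$. Then
\[
X_\lambda=\ch G\times^{\ch B(\lambda)}\{y\in\LG-\ch G:y^2=\e(\lambda)\}.
\]
Sheaves on $X_\lambda$ are thus sheaves on the flag variety of $\ch G(\lambda)$, equivariant for various symmetric subgroups. The orbits of type $\theta$ correspond to the $\ch T$-orbits on
\[
\mathcal Y_\theta=\{\e(u)y_\theta: n(u)\in\Lambda\},\qquad n(u)=\lambda-\rho-(1-\theta)u .
\]
We use (\ref{vd}) and the following known facts.

\begin{description}
\item[(F1)] The parameters on the orbit of $\e(u)y_\theta$ are those of the simple summands of $\mathcal L(n(u))$, one summand for each $T$-orbit in $\mathcal X_\theta$. Suppose the summand over $x$ has the trivial local system. Then the summand over $tx$ has the local system on which $\e(b)\in\ch T^Q$, with $m=(1+\theta)b\in\Lambda$, acts by $m(t)^{-1}$. (Chapters 10--14 \cite{abv}; for these coordinates see Section 3 \cite{av} and Section 2 \cite{aam}.)

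\item[(F2)] Let $\Wh(V)$ be the dual of the space of continuous Whittaker functionals on the smooth globalization of $V_{x_0}$. The functor $\Wh$ is exact \cite{chm}, and kills irreducible modules with non-empty $\tau$-invariant. For any infinitesimal character, $\Wh\,M(\xi)$ is a line if the local system of $\xi$ is trivial, and is zero otherwise (Chapter 14 \cite{abv}). By (\ref{vd}), $\Wh\,\pi(\xi)$ is therefore a line if $P(\xi)$ is the shifted constant sheaf on a component, and is zero otherwise.

\item[(F3)] Let $\alpha$ be a simple root, with intertwining functor $I_\alpha$. If $\alpha$ is not integral, then $I_\alpha$ is an exact equivalence from $\mathcal D_\lambda$-modules to $\mathcal D_{s_\alpha\lambda}$-modules. It commutes with $\Gamma$, takes $\Delta_\xi$ to $\Delta_\xi$, and conjugates types by $s_\alpha$ \cite{bb}. If $\alpha$ is integral, we twist by a line bundle so that $I_\alpha$ preserves $\lambda$. If $\zeta$ then occurs in a stalk of $I_\alpha\Delta_\xi$, the orbits $S_\zeta$ and $S_\xi$ have the same image under the $\mathbb P^1$-fibration of $X_\lambda$ attached to $\alpha$. Finally, a simple root of $R^+(\lambda)$ lies in the $\tau$-invariant of $\pi(\xi)$ exactly when $P(\xi)$ is not a pull-back along its fibration. (\cite{v4}, Chapter 17 \cite{abv}.)

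\item[(F4)] Let $\lambda$ be integrally dominant but singular. There is a smooth projective map $f:X_{\lambda+2\rho}\to X_\lambda$ with connected fibres. Up to shift, $f^*P(\xi)=P(f^*\xi)$, where $f^*\xi$ lives on the open orbit in $f^{-1}(S_\xi)$. The translation functor $\Psi:\mathcal M_{\lambda+2\rho}\to\mathcal M_\lambda$ takes $M(f^*\xi)$ to $M(\xi)$ and $\pi(f^*\xi)$ to $\pi(\xi)$, and kills all other irreducible modules. (Proposition 8.8 and Chapter 16 \cite{abv}.)
\end{description}

To select a representative of each infinitesimal character, write $\C=E\oplus\Q$ as a $\Q$-vector space. Make $E$ an ordered vector space and order $\C$ lexicographically, $E$ first. Every $W$-orbit in $\ft^*$ then has a unique \emph{dominant} element $\lambda=\lambda_E+\lambda_\Q$. It is integrally dominant, and $\lambda_E$ is dominant. The ordering has no effect on our results (Remark \ref{order}).

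\section{Automorphisms}\label{auts}

Let $A$ be a finite group acting on $G$ by automorphisms which preserve the pinning and $J$, and commute with $\delta_0$. It fixes $x_0$ and the Whittaker datum. Through its action on $\Lambda$ it acts by pinned automorphisms on $\LG$ and $\ch G^Q$, and $a(y_\theta)=y_{a\theta a^{-1}}$. Hence $A$ acts on $\mathcal M$ and $\mathcal P$, and the functors $\Gamma$, $\Wh$, $\Psi$ and $f^*$ are equivariant.

This covers the automorphisms in \cite{cm}. An automorphism preserving the conjugacy class of the Whittaker datum can be adjusted by an inner automorphism so as to fix $\delta_0$ and the pinning, and similarly on the dual side. If the result is $a$, then the compatible dual automorphism of \cite{cm} is its transpose, which is our $a^{-1}$.

\begin{definition}
Let $a\in A$ and let $\mathcal C$ be a finite-length category on which $A$ acts. The \emph{twisted Grothendieck group} $K(\mathcal C,a)$ is the complexified Grothendieck group of $\langle a\rangle$-equivariant objects, modulo the relations $[F\otimes\chi]=\chi(a)[F]$ for characters $\chi$ of $\langle a\rangle$.
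\end{definition}

An object induced from a proper subgroup of $\langle a\rangle$ has class zero. A basis is therefore obtained by choosing one equivariant structure on each $a$-fixed simple object. The space $K(\mathcal M,a)$ is the span of the $a$-twisted characters of the strong real forms. It carries the linear form
\[
\wh(V)=\tr(a\,|\,\Wh V).
\]

\section{An equivariant local Langlands Correspondence}\label{llc}

\subsection{Cartan subgroups}\label{cartan}

Fix a regular integrally dominant $\lambda$ and a type $\theta$. For $\mathcal V\in\mathcal C_\theta$ write $\Wh\,\mathcal V=\Wh(\Gamma j_!\mathcal V)$. Whenever $n(u)\in\Lambda$, the space $\Wh\,\mathcal L(n(u))$ is a line by (F1) and (F2), and we put
\[
\mathcal K_u=\mathcal L(n(u))\otimes\big(\Wh\,\mathcal L(n(u))\big)^{-1}.
\]
For $m\in\Lambda$ choose a non-zero function $f_m$ on $\mathcal X_\theta$ with $f_m(tx)=m(t)f_m(x)$ for $t\in Z_\theta$. Since $n(u+m)=n(u)-(1-\theta)m$, multiplication by $f_m$ is an isomorphism $\mathcal L(n(u+m))\to\mathcal L(n(u))$. The function $f_m$ is unique up to a scalar, and this scalar cancels in the induced isomorphism
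\begin{equation}\label{descent}
\mathcal K_{u+m}\longrightarrow\mathcal K_u .
\end{equation}
These isomorphisms are therefore transitive. They are the identity for $m\in(1+\theta)\Lambda_J$, since $f_m$ is then constant. As $n(u)$ is locally constant, the $\mathcal K_u$ descend to a local system $y\mapsto\mathcal K_y$ on $\mathcal Y_\theta$ with values in $\mathcal C_\theta$. It is $\ch T^Q$-equivariant, with $\e(b)$ acting by parallel transport from $u$ to $u+(1+\theta)b$. Define
\[
\Phi_\theta(\mathcal V)_y=\mathrm{Hom}(\mathcal K_y,\mathcal V).
\]

\begin{lem}\label{torus}
The functor $\Phi_\theta$ is an equivalence from $\mathcal C_\theta$ to the equivariant local systems on $\mathcal Y_\theta$. It takes $\mathcal V_\xi$ to the local system of $\xi$. If that local system is trivial, then $\Phi_\theta(\mathcal V_\xi)$ is canonically the constant sheaf with fibre $\Wh\,\mathcal V_\xi$. The family of these functors, for all $\lambda$ and $\theta$, is $A$-equivariant.
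\end{lem}
\begin{proof}
By (F1), $\Phi_\theta(\mathcal V_\xi)$ has rank one on the orbit of $\xi$ and vanishes elsewhere. Suppose $\e(b)$ fixes $y$, so that $m=(1+\theta)b\in\Lambda$. Then $\e(b)$ acts on $\mathcal K_y$ by (\ref{descent}). This is multiplication by the multiple of $f_m$ which equals $1$ on the support of the generic summand, say the orbit of $x$. Hence $\e(b)$ acts on the summand over $tx$ by $m(t)$, and on the corresponding Hom space by $m(t)^{-1}$, in agreement with (F1). Both categories are semisimple, so $\Phi_\theta$ is an equivalence.

The third assertion follows from the canonical identification $\Wh\,\mathcal K_y=\C$. The last holds because $\mathcal K$ is built without choices from data which $A$ preserves.
\end{proof}

\subsection{Reductive groups}\label{red}

Let a superscript $ss$ denote the subcategory of semisimple objects. For regular dominant $\lambda$, intermediate extension turns the functors $\Phi_\theta$ into an equivalence $\Phi:\mathcal M_\lambda^{ss}\to\mathcal P_\lambda^{ss}$.

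For singular dominant $\lambda$, fact (F4) shows that $\Psi\circ\Phi^{-1}\circ f^*$, with $f^*$ shifted to preserve perversity, is an equivalence $\mathcal P_\lambda^{ss}\to\mathcal M_\lambda^{ss}$. Call its inverse $\Phi_0$. For each component $Y$ of $X_\lambda$, the space
\[
\Wh_Y=\Wh\big(\Phi_0^{-1}\C_Y[\dim Y]\big)
\]
is a line by (F2), and $A$ permutes these lines. Set $\Phi(V)=\Phi_0(V)\otimes\Wh_Y$ when $\Phi_0(V)$ is supported on $Y$. Since $A$ permutes the dominant weights, we have proved the following.

\begin{thm}\label{equiv}
There is an $A$-equivariant equivalence $\Phi:\mathcal M^{ss}\to\mathcal P^{ss}$ with $\Phi\,\pi(\xi)\cong P(\xi)$. If $\pi(\xi)$ is generic and $Y$ is the component containing $S_\xi$, then $\Phi\,\pi(\xi)=\C_Y[\dim Y]\otimes\Wh\,\pi(\xi)$, compatibly with $A$.
\end{thm}

The finiteness of $A$ was not used in this section. Passing to isomorphism classes recovers Theorem 4.2 \cite{cm} for the L-group.

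\section{Twisted duality}\label{duality}

Fix $a\in A$. For each $a$-fixed $\xi$ choose an $\langle a\rangle$-equivariant structure $\pi(\xi)^+$. It determines a structure $M(\xi)^+$ and, through $\Phi$, structures $P(\xi)^+$ and $\mu(\xi)^+$. Another choice multiplies the first two classes in $K(\mathcal M,a)$ by a root of unity, and the last two classes in $K(\mathcal P,a^{-1})$ by its inverse. Thus
\begin{equation}\label{pairing}
\langle M(\xi)^+,\mu(\zeta)^+\rangle=e(\xi)\,\delta_{\xi\zeta}
\end{equation}
defines a pairing $K(\mathcal M,a)\times K(\mathcal P,a^{-1})\to\C$ which is independent of the choices.

\begin{thm}\label{main}
For all $a$-fixed complete geometric parameters $\xi$ and $\zeta$,
\[
\langle\pi(\xi)^+,P(\zeta)^+\rangle=e(\xi)(-1)^{d(\xi)}\,\delta_{\xi\zeta}.
\]
Moreover, $\langle V,\C_{X_\lambda}\rangle=\wh(V)$ for $V\in K(\mathcal M_\lambda,a)$.
\end{thm}

The sign $e(\xi)$ depends only on the strong real form, so we omit it throughout the proof. Until further notice $\lambda$ is regular, integrally dominant and fixed by $a$. We put $\sK_\lambda=K(\mathcal M_\lambda,a)$ and $\check\sK_\lambda=K(\mathcal P_\lambda,a^{-1})$, and pair them using the functors $\Phi_\theta$ for this $\lambda$.

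\subsection{Twisted standard characters}

For an $a$-fixed type $\theta$ put
\begin{align*}
\mathcal I_\theta&=\{(x,g)\in\mathcal X_\theta\times Ta: gxg^{-1}=x\},\\
\mathcal J_\theta&=\{(y,s)\in\mathcal Y_\theta\times\ch T^Qa: sys^{-1}=y\}.
\end{align*}
The set $\mathcal I_\theta$, if non-empty, is a torsor under left multiplication by
\[
\mathcal Z_\theta=\{(t,h)\in Z_\theta\times T: h\,a(t)=t\,\theta(h)\}.
\]
The pairs in which $g$ has finite order are Zariski dense in it.

Let $V\in\sK_\lambda$, and let $g\in Ga$ fix $(x,b)\in\mathcal X\times\mathcal B$. Define $f_V(x,g,b)$ to be $(-1)^{q(x)}$ times the alternating trace of $g$ on the stalk of the localization of $V$ at $(x,b)$. Here $q(x)$ is the dimension of a closed $G^x$-orbit in $\mathcal B$. This function is invariant under conjugation by $G$. The algebraic functions $f_V(x,g)=f_V(x,g,b_0)$ on the sets $\mathcal I_\theta$ determine $V$. By (\ref{dim}), if $V=\Gamma j_!\mathcal V$ with $\mathcal V\in\mathcal C_\theta$, then $f_V(x,g)=\pm\tr(g|\mathcal V_x)$ on $\mathcal I_\theta$, with a sign depending only on $\theta$.

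For $(y,s)\in\mathcal J_\theta$ define
\[
\eta(y,s)=\sum_\xi\tr\big(s^{-1}\,|\,\mu(\xi)^+_y\big)\,M(\xi)^+ .
\]
Pairing with $\eta(y,s)$ takes the alternating trace of $s^{-1}$ on the stalk at $y$. These traces separate the points of $\check\sK_\lambda$, so the classes $\eta(y,s)$ span $\sK_\lambda$. Write $y=\e(u)y_\theta$ and $s=\e(b)a$, and put
\begin{equation}\label{nm}
n=\lambda-\rho-(1-\theta)u,\qquad m=(a-1)u+(1+\theta)b .
\end{equation}
Both lie in $\Lambda$. They are the analogues of the extended parameters of \cite{av}. Let $\chi_{y,s}$ be the character $(t,h)\mapsto n(h)\,m(a(t))$ of $\mathcal Z_\theta$.

\begin{lem}\label{eta}
The class $\eta(y,s)$ is the unique $V\in\sK_\lambda$ such that $\wh(V)=1$ and $f_V$ is a $\chi_{y,s}$-eigenfunction supported on $\mathcal I_\theta$.
\end{lem}
\begin{proof}
We have $\mathcal K_y=\bigoplus_\xi\mathcal V_\xi\otimes\Phi_\theta(\mathcal V_\xi)_y^*$. Hence $\eta(y,s)$ is the twisted class of $\Gamma j_!\mathcal K_y$ for the operator induced by $s$. This operator is trivial on $\Wh\,\mathcal K_y=\C$. It is the composite of $a$, parallel transport from $au$ to $u+m$, and (\ref{descent}). Its trace at $(x,g_0a)$ is therefore a constant times $n(g_0)f_m(a(x))$, which is a $\chi_{y,s}$-eigenfunction. Uniqueness holds because $\mathcal I_\theta$ is a torsor.
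\end{proof}

\subsection{Weights}

Assume now that $\lambda_E$ is dominant, and let $\Sigma$ be the set of simple roots orthogonal to it. Then $W(\lambda)\subset W_\Sigma$. An orbit of type $\theta$ carries a connection only if $\theta\lambda_E=-\lambda_E$. The orbits satisfying this condition form an open subset $\Omega\subset\mathcal X\times\mathcal B$. It is the preimage of the set of pairs $(x,P)$ in which $P$ is a parabolic subgroup of type $\Sigma$ opposite to $x(P)$. The stabilizer of such a pair is the fixed group of $x$ in the Levi subgroup $P\cap x(P)$, and $\lambda_E$ vanishes on its Lie algebra.

Consequently, restriction to $\Omega$ loses nothing, and on $\Omega$ the twist by $\lambda_E$ is canonically trivial. We may therefore work on $\Omega$ with the rational twist $\lambda_\Q$. Here we have the equivariant twisted complex mixed Hodge modules of \cite{dv}, with their weights, convolution functors and Hermitian duality.

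Let $\sH_\lambda$ be the twisted Grothendieck group of these objects, in which tensoring with a one-dimensional Hodge structure of weight $j$ is multiplication by $v^j$. It is free over $\C[v,v^{-1}]$ and specializes to $\sK_\lambda$ at $v=1$. It has three bases $\Delta_\xi$, $\IC_\xi$, $\nabla_\xi$, indexed by the $a$-fixed parameters. We give these objects the chosen equivariant structures, and give $\IC_\xi$ weight zero. All other composition factors of $\Delta_\xi$ have negative weight, and those of $\nabla_\xi$ have positive weight. Hence
\begin{equation}\label{weights}
\IC_\xi\in\Delta_\xi+\sum_\zeta v^{-1}\C[v^{-1}]\,\Delta_\zeta,\qquad
\IC_\xi\in\nabla_\xi+\sum_\zeta v\,\C[v]\,\nabla_\zeta .
\end{equation}
Define $\check\sH_\lambda$ and its bases $\check\Delta_\xi$, $\check\IC_\xi$, $\check\nabla_\xi$ in the same way, using $X_\lambda$ and $a^{-1}$. They also satisfy (\ref{weights}). Our pairing extends $\C[v,v^{-1}]$-bilinearly by
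\[
\langle\Delta_\xi,\check\Delta_\zeta\rangle=(-1)^{d(\xi)}\delta_{\xi\zeta}.
\]

Let $|\theta|$ be the expression (\ref{dim}) with $R^+(\lambda)$ in place of $R^+$. Grade the two modules by $\deg v=1$, $\deg\Delta_\xi=-|\theta|$ and $\deg\check\Delta_\xi=|\theta|$, where $\theta$ is the type of $\xi$. The pairing is then homogeneous.

\subsection{Twisted rank one}

Let $\kappa\subset\Sigma$ be an $a$-orbit. Let $L$ be the corresponding standard Levi subgroup, $R_\kappa$ its root system and $W_\kappa$ its Weyl group. Let $w\in W_\kappa$ be the longest element, $\sigma=\sigma_w$ and $\beta=\sum_{\alpha\in\kappa}\alpha$. The system $R_\kappa$ is of type $\mathrm A_1^r$ or $\mathrm A_2^r$, and $W_\kappa^a=\{1,w\}$.

Let $\ell$ be the number of positive integral roots in $R_\kappa$. There are three possibilities: no root of $R_\kappa$ is integral, all are, or the type is $\mathrm A_2^r$ and only the highest roots and their negatives are. Put $\lambda'=w\lambda$ if $\ell=0$, and $\lambda'=\lambda$ otherwise. Then $\lambda'$ is integrally dominant, and
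\[
\nu=(\lambda'-\rho)-w(\lambda-\rho)\in\Z\kappa .
\]
Let $I_\kappa:\sH_\lambda\to\sH_{\lambda'}$ be induced by the intertwining functor for $w$. This is pull-back and direct image with compact support along the pairs of flags in relative position $w$, followed by tensoring with $\mathcal O(\nu)$. We normalize its kernel to be a standard perverse object whose simple quotient has weight zero. The functor is an equivalence of derived categories.

Let $\ch L$ be the dual Levi subgroup and $\ch L_\lambda=\ch L\cap\ch G(\lambda)$. Define $X_\kappa$ by replacing $\ch B(\lambda)$ with $\ch L_\lambda\ch B(\lambda)$ in the description of $X_\lambda$. Let $\check I_\kappa$ be the intertwining operator on $\check\sH_\lambda$ for the longest element of the Weyl group of $\ch L_\lambda$. If $\ell=0$, then $X_\kappa=X_\lambda=X_{\lambda'}$ and $\check I_\kappa=1$.

Let $\check\sH^+$ be the span of the simple objects pulled back from $X_\kappa$. If $\ell>0$, let $\sH^+$ be the span of the simple objects whose $\tau$-invariant contains the simple integral roots of $R_\kappa$. These roots form a single $a$-orbit, so (F3) gives
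\begin{equation}\label{ranks}
\mathrm{rank}\,\sH^++\mathrm{rank}\,\check\sH^+=\mathrm{rank}\,\sH_\lambda .
\end{equation}

The operator $I_\kappa$ preserves the span of the $\Delta_\xi$ with types in a given double coset $W_\kappa\theta W_\kappa$. The system $R_\kappa$ consists of all roots whose restriction to $\ft^a$ lies on a certain line. So for an $a$-fixed type $\theta$, either $\theta R_\kappa\cap R_\kappa=\emptyset$ or $\theta R_\kappa=R_\kappa$. We call the double coset \emph{complex} or \emph{normalizing} accordingly. It contains two $a$-fixed types: the type $\theta_1$ for which $-\theta_1$ is shortest, and a type $\theta_2$. By (\ref{tits}),
\begin{align}
\theta_2&=w\theta_1w, & y_{\theta_2}&=\sigma^{-1}y_{\theta_1}\sigma &&\mbox{(complex)},\label{cx}\\
\theta_2&=w\theta_1, & y_{\theta_2}&=\sigma^{-1}y_{\theta_1} &&\mbox{(normalizing)}.\label{nr}
\end{align}
In the normalizing case $y_{\theta_1}$ permutes the simple root vectors of $\ch L$ and multiplies them by $-1$. In particular it conjugates $\sigma$ to $\sigma^{-1}$.

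We shall use the Lefschetz formula for an automorphism $g$ of finite order of a variety $U$ and a constructible complex $F$ on it:
\begin{equation}\label{lef}
\tr\big(g\,|\,H_c^*(U,F)\big)=\int_{U^g}\tr(g\,|\,F_b)\,d\chi(b).
\end{equation}
The traces are alternating, and the integral is with respect to Euler characteristic.

\begin{lem}\label{quad}
Suppose $\ell>0$.
\begin{enumerate}
\item There is $c\in\C^\times$ such that $I_\kappa$ acts by $-cv^{\ell}$ on $\sH^+$ and by $cv^{-\ell}$ on $\sH_\lambda/\sH^+$.
\item $\sH^+$ is spanned by homogeneous elements.
\item Extend scalars to $\C(v)$, with $\bar v=v$, and put $D(\theta)=\det(1-v^{-2}a\,|\,\ft^\theta)$. Let $\{\,,\}$ be the Hermitian form for which the $\Delta_\xi$ are orthogonal and $\{\Delta_\xi,\Delta_\xi\}=D(\theta)^{-1}$. Then the $cv^{-\ell}$-eigenspace $\sH^-$ is the orthogonal complement of $\sH^+$.
\end{enumerate}
The same holds for $\check I_\kappa$ and $\check\sH^+$, with a constant $\check c$ and with $D(-\theta)$ in place of $D(\theta)$.
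\end{lem}
\begin{proof}
If only the highest roots are integral, let $I'$ be the product of the non-integral functors for one simple root in each factor $\mathrm A_2$. It preserves weights, standard objects and $|\theta|$, and it makes the integral roots of $R_\kappa$ simple. It conjugates $I_\kappa$ to a product of $r$ commuting integral simple intertwining functors. Statements about underlying objects, without $a$, may be transported by $I'$.

(1) The kernel of $I_\kappa$ has one composition factor $\IC_u$ for each $u$ in the integral Weyl group of $R_\kappa$, since the Kazhdan--Lusztig polynomials in types $\mathrm A_1$ and $\mathrm A_2$ are trivial. Only $u=1$ and $u=w$ are $a$-fixed, and these factors have weights $-\ell$ and $0$. So $I_\kappa=C+cv^{-\ell}$ for some $c\neq0$, where $C$ is convolution with $\IC_w$. The image of $C$ lies in $\sH^+$.

A simple object $F$ with the $\tau$-invariant defining $\sH^+$ is sent by $I_\kappa$ to $F[-\ell]$, with its weight raised by $\ell$. Applied to the kernel $\IC_w$, this gives $I_\kappa C=c'v^\ell C$ for some constant $c'$. Hence
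\[
(I_\kappa-c'v^{\ell})(I_\kappa-cv^{-\ell})=0
\]
in the twisted Grothendieck ring of kernels. Each simple basis vector of $\sH^+$ has eigenvalue in $\C^\times v^\ell$, so its eigenvalue is $c'v^\ell$.

At $v=1$ the coefficient of $I_\kappa$ in $I_\kappa^2$ is $c+c'$. By (\ref{lef}), it is the integral of a constant over the $a$-fixed flags of $L$ opposite to both $b_0$ and $\sigma b_0$. This set is a copy of $\C^\times$; on the dual side it may instead be empty. So $c'=-c$.

(2) Let $\xi$ index a simple basis vector of $\sH^+$. Restrict $\IC_\xi$ to the preimage of the image of its orbit in the partial flag variety of $\kappa$, and extend by zero to obtain $C_\xi$. The $C_\xi$ form a basis of $\sH^+$.

If all of $R_\kappa$ is integral, then $C_\xi$ is the extension by zero of a connection. The coefficient of $\Delta_\zeta$ in it is a constant times $v^{-k}$, where $k$ is the codimension of the orbit of $\zeta$ in the support. By (\ref{dim}), $k=|\theta_\xi|-|\theta_\zeta|$, because $W_\kappa$ preserves the set of positive non-integral roots. So $C_\xi$ is homogeneous. The same argument applies to $\check\sH^+$, since $d(\xi)+|\theta_\xi|$ is constant on each component.

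Suppose only the highest roots are integral. On a complex double coset, $I_\kappa$ takes each $\Delta_\xi$ of type $\theta_2$ to a constant times some $\Delta_\zeta$ of type $\theta_1$, and $|\theta_1|=|\theta_2|+\ell$. The homogeneous elements $(I_\kappa-cv^{-\ell})\Delta_\xi$ span this part of $\sH^+$.

On a normalizing double coset, a type which carries a connection preserves the integral roots of $R_\kappa$. All such types therefore lie in one coset of the integral Weyl group of $R_\kappa$. After applying $I'$, this group is a standard parabolic subgroup. Orbits in its partial flag variety with the same relative position have no closure relations among them. Hence $I'C_\xi$ is the extension by zero of a connection, and the previous computation applies.

(3) Consider the Euler form
\[
(F,F')=\sum_{i,j}(-1)^i\,\tr\big(a\,|\,\mathrm{gr}^W_j\mathrm{Ext}^i_G(F,F')\big)\,v^j .
\]
It is sesquilinear for the involution which conjugates $\C$ and inverts $v$, and it is invariant under the equivalence $I_\kappa$. By (1), $(\sH^-,\sH^+)=0$. The stabilizer of $(x,b_0)$ is an extension of $T^\theta$ by a unipotent group, so adjunction gives
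\[
(\Delta_\xi,\nabla_\zeta)=\delta_{\xi\zeta}\det(1-v^2a\,|\,\ft^\theta)^{-1}.
\]
Hermitian duality induces a $\C$-linear involution $\mathbb D$ of $\sH_\lambda$ which inverts $v$ and exchanges $\Delta_\xi$ with $\nabla_\xi$. It fixes $\IC_\xi$, because the equivariant local systems involved are unitary. So it preserves $\sH^+$. Replacing $v$ by $v^{-1}$ in $(F,\mathbb DF')$ yields $\{F,F'\}$. Thus $\sH^-$ and $\sH^+$ are orthogonal, and their dimensions are complementary. On the dual side $\ft^\theta$ is replaced by $(\ft^*)^{-\theta}$.
\end{proof}

At $v=1$, the operator $I_\kappa$ multiplies $\wh$ by a non-zero constant. For $\ell>0$ the constant is $c$, by (F2) and Lemma \ref{quad}. For $\ell=0$ we use the isomorphism $\Gamma I_\kappa\cong\Gamma$. It is natural on all $\mathcal D_\lambda$-modules, hence unique up to a scalar, hence compatible with $a$ up to a scalar. Let $\st:\sK_\lambda\to\sK_{\lambda'}$ be the multiple of $I_\kappa|_{v=1}$ which satisfies $\wh\circ\st=\wh$.

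\begin{prop}\label{key}
If $F\in\check\sK_\lambda$ is pulled back from $X_\kappa$, then $\langle\st V,F\rangle=\langle V,F\rangle$ for all $V\in\sK_\lambda$.
\end{prop}
\begin{proof}
We may take $V=\eta(y,s)$, with coordinates $u,b,n,m$ as in (\ref{nm}). Let $U$ be the affine space of flags in relative position $w$ to $b_0$. For $g=g_0a$ of finite order, (\ref{lef}) gives
\begin{equation}\label{tlef}
f_{\st V}(x,g)=\mathrm{const}\cdot\nu(g_0)\int_{U^g}f_V(x,g,b')\,d\chi(b').
\end{equation}
The set $U^g$ is the single point $\sigma b_0$, unless $\beta(g_0)=1$ in type $\mathrm A_1^r$ or $\beta(g_0)=\pm1$ in type $\mathrm A_2^r$.

Let $O\subset X_\kappa$ be the orbit containing the image of $y$. We say that a pair $(y',s')$, for $\lambda$ or for $\lambda'$, \emph{lies over} $O$ if $y'$ maps into $O$. Factoring $I_\kappa$ into simple intertwining functors and using (F3), we see that $\st V$ is a combination of classes $\eta(y',s')$ with $(y',s')$ over $O$.

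\emph{Case 1: the double coset is complex.} Here $\theta\beta\ne-\beta$, so $\beta$ is non-trivial on the identity component of $T^\theta$. For generic $(x,g)$, formula (\ref{tlef}) becomes
\[
f_{\st V}(x,g)=\mathrm{const}\cdot\nu(g_0)\,f_V(\sigma^{-1}x\sigma,\sigma^{-1}g\sigma).
\]
This is an eigenfunction on $\mathcal I_{w\theta w}$ with coordinates $(wn+\nu,wm)$. By (\ref{cx}), conjugating $(y,s)$ by a suitable one of $\sigma^{\pm1}$ gives a pair $(y',s')$ for $\lambda'$, with $(u',b')=(wu,wb)$. By (\ref{nm}) its coordinates are also $(wn+\nu,wm)$. Lemma \ref{eta} now gives $\st V=\eta(y',s')$. The two pairs have conjugate images on $X_\kappa$, so $F$ has the same trace at both.

\emph{Case 2: $R_\kappa$ has type $\mathrm A_1^r$, and every pair over $O$ has $\theta=-1$ on $\kappa$.} Then $\theta=\theta_1$, and $f_{\st V}$ is supported on $\mathcal I_\theta$. For $(x,g)\in\mathcal I_\theta$ we have $\beta(g_0)=\pm1$. If $\beta(g_0)=-1$, the integral in (\ref{tlef}) is $f_V(x,g,\sigma b_0)$.

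If $\beta(g_0)=1$, the flags of $L$ fixed by $g$ form a projective line. Those of type $\theta$ form a copy of $\C^\times$ containing $b_0$ and $\sigma b_0$. The integrand is constant on this set and vanishes elsewhere. As $\chi(\C^\times-\{b_0\})=-1$, the integral is $-f_V(x,g,\sigma b_0)$. In both events
\[
f_{\st V}(x,g)=\mathrm{const}\cdot(\nu+\beta)(g_0)\,f_V(\sigma^{-1}x\sigma,\sigma^{-1}g\sigma),
\]
with the same constant. This has coordinates $(wn+\nu+\beta,wm)$.

On the dual side, $\sigma y_\theta\sigma^{-1}=\sigma^2y_\theta=\e(-\beta/2)y_\theta$. So the $\sigma$-conjugate of $(y,s)$ has $(u',b')=(wu-\beta/2,wb)$, and its coordinates are again $(wn+\nu+\beta,wm)$. We conclude as in Case 1.

\emph{Case 3: all other normalizing cases.} The group $\mathcal Z_L=\mathcal Z_\theta\cap Z(L)^2$ is the same for $\theta_1$ and $\theta_2$. Its action on trace functions commutes with (\ref{tlef}). Indeed, $\nu$ is trivial on $Z(L)$, and each triple $(x,g,b')$ in the integral is $L$-conjugate to a triple $(x',g',b_0)$ with $(x',g')$ in $\mathcal I_{\theta_1}$ or $\mathcal I_{\theta_2}$. Therefore
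\[
\st\,\eta(y,s)=\sum_ic_i\,\eta(y_i,s_i),
\]
where each $(y_i,s_i)$ lies over $O$ and $\chi_{y_i,s_i}=\chi_{y,s}$ on $\mathcal Z_L$. Applying $\wh$ gives $\sum c_i=1$. The next lemma shows that $F$ has the same trace at every $(y_i,s_i)$ as at $(y,s)$, and this completes the proof.
\end{proof}

\begin{lem}\label{sep}
In Case 3, suppose that $(y,s)$ and $(y',s')$ lie over $O$, and that their characters agree on $\mathcal Z_L$. Then an equivariant complex on $X_\kappa$ has the same trace at both pairs.
\end{lem}
\begin{proof}
Let $\tilde L$ be the topological universal cover of $\ch L$, with exponential $\tilde\e$. Its kernels over $\ch L$ and $\ch L^Q$ are
\[
\Pi=\Lambda/\Z\kappa=X^*(Z(L)),\qquad \Pi_J=\Lambda_J/\Z\kappa .
\]
Conjugation by $y_{\theta_1}$ lifts to an involution $j$ of $\tilde L$, which commutes with $a$ and acts on $\Pi$ by $-\theta$. In $\tilde L\rtimes\langle j,a\rangle$ choose lifts $\tilde y\in\tilde Lj$ and $\tilde s\in\tilde La$ of $y$ and $s$. Define $n,m\in\Pi$ by
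\[
\tilde y^2=\tilde\e(\lambda-\rho)\,n^{-1},\qquad \tilde s\tilde y\tilde s^{-1}=m\,\tilde y .
\]
Other lifts change $(n,m)$ by $(-(1-\theta)p,\ (a-1)p+(1+\theta)p')$, with $p\in\Pi$ and $p'\in\Pi_J$. So the character $n(h)m(a(t))$ of $\mathcal Z_L$ is well defined. Since $\tilde\e(\rho)$ is central, this character is unchanged when $y$, $s$ and $\lambda$ are simultaneously conjugated by $\ch L$.

By (\ref{nr}) we may take $\tilde y=\tilde\e(u)j$ for $\theta_1$, and $\tilde y=\tilde\e(u)\tilde\sigma^{-1}j$ for $\theta_2$. Here the Tits lift $\tilde\sigma$ is fixed by $a$ and inverted by $j$. With these lifts, $n$ and $m$ are the images of (\ref{nm}). The character is therefore the restriction of $\chi_{y,s}$.

If $(y',s')$ belongs to $\lambda'\neq\lambda$, conjugate it by $\sigma^{-1}$. Two elements of $\ch L\,y_{\theta_1}$ which are conjugate under $\ch L_\lambda\ch B(\lambda)$ are conjugate under its Levi factor $\ch L_\lambda$. So we may assume that $y'=y$ and $s'=rs$, where $r$ lies in the centralizer $C$ of $y$ in $\ch L_\lambda^Q$. The equation $\tilde r\tilde y\tilde r^{-1}=\partial(r)\tilde y$ defines a homomorphism
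\[
\partial:\pi_0(C)\longrightarrow \Pi^\theta/(1+\theta)\Pi_J ,
\]
which intertwines conjugation by $s$ with $a$. Replacing $s$ by $rs$ adds $\partial(r)$ to $m$.

We claim that $\partial$ is bijective. If $\partial(r)=0$, then $r$ has a lift fixed by $\tilde y$. The fixed group of $\tilde y$ in $\tilde L$ is connected, by Steinberg's theorem (Section 8 \cite{st}), and its image lies in $C$. This proves injectivity.

Surjectivity may be checked for any pair over $O$. For $p\in\Lambda^\theta$ we have $\partial(\e(p/2))=p$. So it suffices to show that $\Lambda^\theta\to\Pi^\theta$ is onto. Let $p\in\Lambda$, and suppose $\gamma=(1-\theta)p\in\Z\kappa$. We need $\gamma\in(1-\theta)\Z\kappa$.

In type $\mathrm A_1^r$, we are not in Case 2, so we may choose the pair for which no root of $\kappa$ is negated by $\theta$. Then $\theta$ is a signed permutation of $\kappa$ whose $(-1)$-eigenlattice is $(1-\theta)\Z\kappa$. In type $\mathrm A_2^r$, we have $2\gamma=(1-\theta)\gamma$. We also have $3\gamma=(1-\theta)(3p_L)$, where $p_L$ is the projection of $p$ to the weight lattice of $R_\kappa$, and $3p_L\in\Z\kappa$. Subtracting proves the claim.

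The target of $\partial$ is the character group of the finite group
\[
\{t\in Z(L):t\theta(t)\in J\}/(1-\theta)Z(L).
\]
The image of $\mathcal Z_L$ in this group is the subgroup fixed by $a$. Our hypothesis therefore says that $\partial(r)$ lies in the image of $1-a$. Since $\partial$ is bijective, $rs\in C^0\,r_1sr_1^{-1}$ for some $r_1\in C$. The trace on the stalk at $y$ is locally constant on $Cs$ and invariant under $C$-conjugation, so the lemma follows.
\end{proof}

\begin{prop}\label{inv}
There is $c_\kappa\in\C^\times$ such that $\langle I_\kappa V,\check I_\kappa F\rangle=c_\kappa\langle V,F\rangle$ for all $V\in\sH_\lambda$ and $F\in\check\sH_\lambda$.
\end{prop}
\begin{proof}
If $\ell=0$, then $I_\kappa$ takes each $\Delta_\xi$ to a constant multiple of $\Delta_\xi$, and the assertion is Proposition \ref{key}.

Suppose $\ell>0$. At $v=1$, $\st$ acts by $-1$ on $\sH^+$. By Proposition \ref{key}, the pairing between $\sH^+$ and $\check\sH^+$ vanishes at $v=1$. By Lemma \ref{quad}(2) it vanishes identically. By (\ref{ranks}), these subspaces are exact annihilators of each other over $\C(v)$.

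Let $\iota$ be the conjugate-linear map with $\iota(\check\Delta_\xi)=(-1)^{d(\xi)}D(\theta_\xi)\Delta_\xi$. It satisfies $\langle V,F\rangle=\{\iota F,V\}$. Hence $\iota\check\sH^+=(\sH^+)^\perp=\sH^-$, by Lemma \ref{quad}(3). The product
\[
D(\theta)D(-\theta)=\det(1-v^{-2}a\,|\,\ft)
\]
is independent of $\theta$, so $\iota$ preserves orthogonality. Therefore $\iota\check\sH^-=\sH^+$, and $\langle\sH^-,\check\sH^-\rangle=0$. On both of the remaining summands, $\sH^+\times\check\sH^-$ and $\sH^-\times\check\sH^+$, the product of the eigenvalues is $-c\check c$.
\end{proof}

\subsection{The long intertwining functor}

The next lemma does not involve $a$. Let $K$ be open in the fixed group of an involution $\theta$ of a connected reductive group, and let $w_0$ be the longest element of the Weyl group. Given a $K$-orbit $S$ in the flag variety, choose $b\in S$ and a $\theta$-stable maximal torus in $b$. Let $b^-$ be the opposite Borel subgroup and $S^-$ its orbit. The type of $S^-$ is the $w_0$-conjugate of the type of $S$.

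\begin{lem}\label{long}
Let $F$ be a $K$-equivariant twisted complex whose $!$-restriction to $\overline{S^-}$ vanishes. Then the stalk of $I_{w_0}F$ at $b$ vanishes.
\end{lem}
\begin{proof}
We argue by induction on $\dim S$, for all twists at once.

Suppose some complex simple root $\alpha$ has $\theta\alpha<0$. The $\alpha$-line through $b$ is the union of an affine line in $S$ and a point $b_1$ of a smaller orbit $S_1$. Hence the stalk of $I_{w_0}F$ at $b$ is a shift of the stalk of $I_\alpha I_{w_0}F$ at $b_1$. With $\alpha^*=-w_0\alpha$, the latter complex is $I_{w_0}I_{\alpha^*}F$. The root $\alpha^*$ is complex for $S^-$, and is sent to a negative root. So $\overline{S^-}$ is a union of $\alpha^*$-lines, and it contains $S_1^-$. The functor $I_{\alpha^*}$ commutes with $!$-restriction to such a union. We may thus apply the induction hypothesis to $I_{\alpha^*}F$ and $S_1$.

Otherwise, each simple root is either real or sent by $\theta$ to a positive root. The cocharacter $2\rho^\vee+2\theta\rho^\vee$ of $K$ is then dominant, and all roots of its centralizer $L_0$ are real. Let $\mathcal F$ be the $L_0$-orbit of $b^-$. The $(K\cap L_0)$-orbit of $b^-$ is open in $\mathcal F$, so $\mathcal F\subset\overline{S^-}$.

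The stalk in question is a shift of $H_c^*(U,F)$, where $U$ is the cell of flags opposite to $b$. The cocharacter, or its inverse, contracts $U$ onto $U\cap\mathcal F$, and $F|_U$ is monodromic for this action. By the contraction principle,
\[
H_c^*(U,F)=H_c^*(U\cap\mathcal F,i^!F)=0,
\]
where $i$ is the inclusion of $U\cap\mathcal F$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\lambda$ be regular, dominant and $a$-fixed. Let $w_\Sigma$ and $w_\lambda$ be the longest elements of $W_\Sigma$ and $W(\lambda)$. Write $w_\Sigma$ as a product of longest elements $w$ for orbits $\kappa\subset\Sigma$, with lengths adding. The composite $I$ of the corresponding operators $I_\kappa$ is the intertwining operator for $w_\Sigma$. It ends at $\lambda^*=w_\Sigma w_\lambda\lambda$.

Along this product each positive integral root changes sign exactly once. So the composite $\check I$ of the $\check I_\kappa$ is the intertwining operator for $w_\lambda$. By Proposition \ref{inv},
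\begin{equation}\label{longinv}
\langle IV,\check IF\rangle=\mathrm{const}\cdot\langle V,F\rangle,
\end{equation}
with a non-zero constant.

Choose a positive definite form on $\Lambda\otimes\Q$ invariant under $W$ and $x_0$, and put $\hgt(\theta)=(\lambda_\Q,\theta\lambda_\Q)$. Passing to an orbit in the boundary strictly lowers the type in the Bruhat order. This applies to $\theta$ and $W_\Sigma$ on $\Omega$, and to $-\theta$ and $W(\lambda)$ on $X_\lambda$. The weight $\lambda_\Q$ is regular dominant for both groups. So passing to the boundary strictly \emph{increases} $\hgt$ on $\Omega$, and strictly \emph{decreases} it on $X_\lambda$.

Suppose $\langle\nabla_\xi,\check\nabla_\zeta\rangle\neq0$. Then some parameter occurs in the standard expansions of both $\nabla_\xi$ and $\check\nabla_\zeta$. It follows that
\begin{equation}\label{ineq}
\hgt(\theta_\xi)\le\hgt(\theta_\zeta),\quad\mbox{with equality only if }\xi=\zeta .
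\end{equation}
By (\ref{longinv}), some parameter $\xi'$ also occurs in the standard expansions of both $I\nabla_\xi$ and $\check I\check\nabla_\zeta$. Let $\theta'$ be its type relative to $\lambda^*$, and put $\theta''=w_\Sigma\theta'w_\Sigma$.

Apply Lemma \ref{long} to the fibres of $\Omega$ over the partial flag variety of $\Sigma$. It shows that the orbit of $\xi$ lies in the closure of an orbit of type $\theta''$. Hence $\hgt(\theta_\xi)\ge\hgt(\theta'')$.

Relative to $\lambda$, the dual orbit $S_{\xi'}$ has type $w_\lambda\theta''w_\lambda$. Its opposite therefore has type $\theta''$. Lemma \ref{long} for $\ch G(\lambda)$ gives $\hgt(\theta_\zeta)\le\hgt(\theta'')$.

Together with (\ref{ineq}), these inequalities force $\xi=\zeta$. In that case only the leading terms contribute, so
\[
\langle\nabla_\xi,\check\nabla_\zeta\rangle=(-1)^{d(\xi)}\delta_{\xi\zeta}.
\]
Now expand $\langle\IC_\xi,\check\IC_\zeta\rangle$ in the two ways given by (\ref{weights}). The difference
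\[
\langle\IC_\xi,\check\IC_\zeta\rangle-(-1)^{d(\xi)}\delta_{\xi\zeta}
\]
lies in both $v^{-1}\C[v^{-1}]$ and $v\C[v]$, so it is zero. Setting $v=1$ proves the first assertion for regular $\lambda$.

Let $\lambda$ be singular. Use $\Phi_0$ to match the equivariant structures, and \emph{define} a pairing by the formula of the theorem for irreducible objects. By (F4) and the regular case,
\[
\langle\Psi V,F\rangle=\langle V,f^*F\rangle,
\]
as one checks on simple objects. Take $V=M(f^*\xi)^+$ and $F=\mu(\zeta)^+$. On the orbit of $f^*\xi$, the sheaf $f^*\mu(\zeta)^+$ vanishes unless $S_\zeta=S_\xi$. If the orbits agree, it is the local system of $f^*\zeta$ with its matched structure. So this pairing satisfies (\ref{pairing}).

Passing from $\Phi_0$ to $\Phi$ multiplies both definitions of the pairing by the same scalar on each $a$-stable component. This is legitimate because, by (\ref{vd}), all composition factors of $M(\xi)$ have parameters on the component of $\xi$. The first assertion follows in general.

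Finally, $\C_{X_\lambda}$ is the sum of the constant sheaves on the components. For irreducible $V$, the last assertion follows from the first, together with (F2) and Theorem \ref{equiv}. \qed

\begin{rem}\label{order}
The equivalence $\Phi$ does not depend on the ordering of $\C$. Two equivariant equivalences inducing the same bijection differ by a character of the stabilizer of each $\xi$. So it suffices to compare the pairings for each $a$.

Two regular integrally dominant $a$-fixed representatives of an infinitesimal character are joined by steps $\lambda\mapsto\lambda'$ with $\ell=0$. For such steps, Proposition \ref{key} used neither weights nor the condition $\kappa\subset\Sigma$, and $\st$ is the identity on twisted characters. So the pairings agree.

In the singular case, the same steps reduce us to comparing translation from $\lambda+2\rho$ with translation from $\lambda+2p\rho$, for some $p\in W^a$. Tensoring with a line bundle identifies the two constructions of Section \ref{cartan}, apart from their Whittaker lines. By (F2) the two forms $\wh$ are proportional on each component, and the last step of Section \ref{red} removes the constant.
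\end{rem}

\section{Disconnected groups and twisted endoscopy}\label{endo}

\subsection{The inner forms of $G\rtimes A$}

For a strong real form $\delta$, let $\tilde G(\R,\delta)$ be its centralizer in $G\rtimes A$. For an L-parameter $\phi$, let $\tilde S_\phi$ be its centralizer in $\ch G^Q\rtimes A$.

\begin{cor}\label{disc}
The equivalence $\Phi$ induces a bijection between
\begin{itemize}
\item the $(G\rtimes A)$-classes of pairs $(\delta,\tilde\pi)$, with $\delta^2\in J$ and $\tilde\pi$ an irreducible admissible representation of $\tilde G(\R,\delta)$, and
\item the $(\ch G^Q\rtimes A)$-classes of pairs $\tilde\xi=(\phi,\tilde\tau)$, with $\tilde\tau$ an irreducible representation of $\pi_0(\tilde S_\phi)$.
\end{itemize}
It is compatible with restriction to subgroups of $A$. The multiplicities in standard representations of the disconnected groups are
\[
[M(\tilde\xi):\pi(\tilde\zeta)]=\sum_i(-1)^i\,\big[\mathcal H^{\,i-d(\tilde\zeta)}P(\tilde\zeta):\mu(\tilde\xi)\big].
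\]
\end{cor}
\begin{proof}
The first set indexes the simple $A$-equivariant objects of $\mathcal M^{ss}$. The second indexes those of $\mathcal P^{ss}$. Indeed, $\tilde S_\phi$ and the stabilizer of the corresponding geometric parameter have the same image in $A$, and their intersections with $\ch G^Q$ have the same component group (Lemma 7.5 \cite{abv}). Theorem \ref{equiv} gives the bijection and its compatibility with restriction.

Average the pairings (\ref{pairing}) over $a\in A$. For semisimple equivariant $V$ and $F$, Theorem \ref{main} expresses the pairing for $a$ as a signed trace of $a$ on $\mathrm{Hom}(F,\Phi V)$. The average is the signed dimension of the space of invariants. The same argument applies to standard objects, by (\ref{pairing}). So the averaged pairing satisfies both identities of (\ref{vd}) for equivariant objects. Computing $\langle M(\tilde\xi),P(\tilde\zeta)\rangle$ in the two ways gives the formula.
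\end{proof}

\subsection{Lifting of L-packets and Arthur packets}

Take a twisted endoscopic datum as in Section 5.1 \cite{cm}. In our notation it consists of an element $s\in\ch G^Qa^{-1}$ and an E-group $\ch H^\Gamma$ which is open in the fixed points of $s$ on $\LG$. As in Section 5.2 \cite{cm}, we may assume that $s$ acts with finite order.

The map $\epsilon:X(\ch H^\Gamma)\to X(\LG)$ has image in the fixed points of $s$. So $s$ acts on $\epsilon^*F$ for every $\langle a\rangle$-equivariant $F$. Let $\epsilon_s^*F$ be the sum of the classes of its eigensheaves, weighted by their eigenvalues. For a strongly stable virtual character $\eta$ of $H$, define $\mathrm{Lift}\,\eta\in K(\mathcal M,a)$ by
\[
\langle\mathrm{Lift}\,\eta,F\rangle=\langle\eta,\epsilon_s^*F\rangle_H,\qquad F\in K(\mathcal P,a^{-1}).
\]
This is the lifting of \cite{cm}, with the missing normalization supplied by $\Phi$.

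For $p\in X(\ch H^\Gamma)$, let $\eta_p^{loc}$ be the stable sum of standard characters whose pairing with a sheaf is the Euler characteristic of its stalk at $p$. For an Arthur parameter $\psi_H$, let $\eta_{\psi_H}$ be its stable character in the sense of \cite{abv}, and put $\psi=\epsilon\circ\psi_H$. We write $\tau_\psi^{mic}(P)$ for the microlocal stalk of a perverse sheaf $P$ at $\psi$ (Chapter 24 \cite{abv}).

\begin{thm}\label{lift}
For every such endoscopic datum,
\begin{align*}
\mathrm{Lift}\,\eta_p^{loc}&=\sum_\xi e(\xi)\,\tr\big(s\,|\,\mu(\xi)^+_{\epsilon(p)}\big)\,M(\xi)^+,\\
\mathrm{Lift}\,\eta_{\psi_H}&=\sum_\xi e(\xi)(-1)^{d(\xi)-\dim S_\psi}\,\tr\big(s\,|\,\tau^{mic}_\psi(P(\xi)^+)\big)\,\pi(\xi)^+ .
\end{align*}
The sums run over the $a$-fixed parameters, and each summand is independent of the choice of $\pi(\xi)^+$. In particular, $\mathrm{Lift}\,\eta_{\psi_H}$ is a combination of twisted characters of members of the Arthur packet of $\psi$.
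\end{thm}
\begin{proof}
For the first identity, pair with $\mu(\xi)^+$ and use (\ref{pairing}). For the second, we use the microlocal fixed-point formula
\[
\langle\eta_{\psi_H},\epsilon_s^*P\rangle_H=(-1)^{\dim S_\psi}\,\tr\big(s\,|\,\tau_\psi^{mic}(P)\big)
\]
(Theorem 25.8 and Proposition 22.9 \cite{abv}; see Section 5.4 \cite{cm}). Take $P=P(\xi)^+$ and apply Theorem \ref{main}.
\end{proof}

For general linear groups this recovers the lifting of \cite{aam} and \cite{am}. It applies equally to non-quasisplit forms, to the outer automorphism of $\mathrm E_6$, and to lifting from $\mathrm G_2$ to $\mathrm D_4$ by triality.

The characters $\eta_p^{loc}$ span the strongly stable virtual characters. Consequently, if the first identity of Theorem \ref{lift} holds with Kottwitz--Shelstad transfer in place of $\mathrm{Lift}$, then so does the second. The twisted character identities for real Arthur packets are thereby reduced to an identity for standard representations. That identity remains to be proved in general.

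\end{document}
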